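\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Note on additive sets with subquadratic doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every additive set $A$ with $|A+A|\le K|A|$ splits into at most $K|A|^\eta$ sets $A'$ satisfying $|kA'|\le |A|^{O_\eta(k^\eta)}$ for all $k$. The number of parts is essentially optimal, and the result has content for all $K\le |A|^{1-\eps}$. In particular, if $|A+A|\le |A|^{2-\eps}$, or if $E(A)\ge |A|^{5/2+\eps}$, then a polynomially large subset of $A$ lies in a progression of rank $O_\eta((\log |A|)^{1+\eta})$.
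\end{abstract}

\maketitle

\section{Introduction}

By an \emph{additive set} we mean a finite, nonempty set $A$ of elements of an abelian group. We write $kA$ for its $k$-fold sumset and $E(A)$ for its \emph{energy}, which counts the solutions of $a_1+a_2=a_3+a_4$ in $A$. Apart from constant factors, $|A+A|$ lies between $|A|$ and $|A|^2$, while $E(A)$ lies between $|A|^2$ and~$|A|^3$. The inverse theory of set addition describes the sets near one end of these ranges. Freiman's theorem~\cite{F} deals with small sumsets, and the theorem of Balog, Szemer\'edi~\cite{BS}, and Gowers~\cite{G} reduces the case of large energy to it. Reiher and Schoen~\cite{RS} gave the latter result the following form, in which the size of $A'$ is essentially best possible.

\begin{thm}\label{t:RS}
If $\eps\in(0,1/2)$ and $E(A)\ge |A|^3/K$, then some set $A'\subseteq A$ with $|A'|\ge(1-\eps)K^{-1/2}|A|$ satisfies $|A'-A'|\le O_\eps(K^4|A'|)$. \qed
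\end{thm}

In applications $K$ is often a sizeable power of $|A|$, and then such statements stop saying anything. Theorem~\ref{t:RS} becomes trivial at $K=|A|^{1/4}$. The versions of Freiman's theorem due to Sanders~\cite{Sa2} and Raghavan~\cite{R} lose a superpolynomial function of~$K$, so they are void when $K$ is any fixed power of $|A|$. This also applies to the recent improvements of Bogolyubov's lemma in~\cite{Fei,HKL,PRS}. In groups of bounded exponent the work of Gowers, Green, Manners, and Tao~\cite{GGMT,GGMT2} reaches $K=|A|^c$ for a small constant~$c$. Finally, Sanders~\cite{Sa1} and Schoen and Shkredov~\cite{SS} find large subsets spanned by $K^{O(1)}\log|A|$ elements, which in this range is again a power of~$|A|$. We know of no earlier structure theorem that applies under the hypothesis $|A+A|\le |A|^{1.9}$.

This raises two questions. How large may $K$ be before all structure disappears, and how much of $A$ is structured up to that point? We measure structure by the growth of $\log|kA'|$, which for a generic set is essentially linear in $k$ as long as $k$ is small compared to $|A'|$. An example shows what one can hope for. Take a finite abelian group $V$ and the standard basis $e_1,\dots,e_K$ of $\ZZ^K$, and put
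\[
 A=V\times\{e_1,\dots,e_K\}\,.
\]
Then $|A+A|\le K|A|$ and $E(A)\ge |A|^3/K$. A subset $A'$ meeting $j$ cosets of $V$ has $|jA'|\ge 2^{j-1}$. So if $\log|kA'|\le Ck^\eta\log|A|$ holds for all $k$ and some $\eta<1$, then $A'$ meets only $(\log|A|)^{O(1)}$ cosets. Hence about $K$ slowly growing sets are needed to cover $A$. Our main result says that about $K$ of them always suffice, however large $K$ is.

\begin{thm}\label{t:main}
For every $\eta>0$ there is a constant $C$ with the following property. If two additive sets $A$, $B$ in the same group have at most $n$ elements each and satisfy $|A+B|\le K|B|$, then $A$ can be partitioned into at most $Kn^\eta$ sets $A'$ such that
\begin{equation}\label{e:slow}
 |kA'|\le n^{Ck^\eta}\qquad\text{for all }k\ge 1\,.
\end{equation}
\end{thm}

Thus $|A+A|\le |A|^{2-\eps}$ yields a slowly growing subset of size $|A|^{\eps-\eta}$. More generally, if $|tA|\le |A|^{t-\eps}$ for some fixed $t\ge 2$, then one of the sets $B=jA$ with $j<t$ satisfies the hypothesis with $K=|A|^{1-\eps/(t-1)}$. So there is a gap: either all sumsets $tA$ are nearly as large as possible, or a polynomially large part of $A$ hardly grows at all. The accompanying theorem of Balog--Szemer\'edi--Gowers type has content whenever $E(A)\ge |A|^{5/2+\eps}$.

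\begin{thm}\label{t:energy}
For every $\eta>0$ there is a constant $C$ such that every additive set $A$ with $E(A)\ge |A|^3/K$ has a subset $A'$ with
\[
 |A'|\ge |A|^{1-\eta}/K^2\qquad\text{and}\qquad |kA'|\le |A|^{Ck^\eta}\quad\text{for all }k\ge 1\,.
\]
\end{thm}

Slow growth translates into algebraic structure.

\begin{cor}\label{c:alg}
Let $\eta>0$, and let $A$ be an additive set with $|A|\ge 2$ in a group $G$. Suppose that $|A+A|\le K|A|$ or that $E(A)\ge |A|^3/\sqrt K$.
\begin{enumerate}
\item[(a)] There are $x_1,\dots,x_r\in G$ with $r\le O_\eta((\log|A|)^{1+\eta})$ such that at least $|A|^{1-\eta}/K$ elements of $A$ have the form $\sum_i\eps_ix_i$ with $\eps_i\in\{-1,0,1\}$.
\item[(b)] If $G$ has exponent $m$, then at least $|A|^{1-\eta}/K$ elements of $A$ lie in one coset of a subgroup of order at most $|A|^{O_{m,\eta}(1)}$.
\end{enumerate}
\end{cor}

All these results come from the following statement about Shannon entropy. The quantity $H(X\mid X+Z)$ measures how far the sum is from determining its summands.

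\begin{thm}\label{t:ent}
For every $\eta>0$ there is a constant $C$ with the following property. If $X$ and $Z$ are independent random elements of an abelian group, each taking at most $n$ values, then the support of $X$ contains a set $A'$ which satisfies~\eqref{e:slow} and
\[
 |A'|\ge n^{-\eta}\exp H(X\mid X+Z)\,.
\]
\end{thm}

The proof has two main steps. A minimisation argument (Lemma~\ref{l:dec}) first produces a distribution whose $k$-fold sums have entropy $O(k^\theta\log n)$ for some $\theta<1$. We then show that no exponent strictly between $0$ and $1$ is stable (Proposition~\ref{p:gap}). For this we factor out all slowly growing random variables at once and prove that nothing is left.

Several ingredients are borrowed. Minimising an entropy functional and comparing sums with fibres is the method of~\cite{GGMT}; see also Petridis' minimal ratios~\cite{P} and Ar\i kan's polarisation~\cite{Ar}. Arrays of independent copies and binary expansions of dilates are used in~\cite{GGMT2,R}. The computation in Lemma~\ref{l:bsg} adapts the entropic Balog--Szemer\'edi--Gowers lemma from~\cite{T,GGMT}, and the passage to a limit is modelled on Hrushovski's coarse dimension~\cite{H}.

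We leave three matters open. Our argument uses compactness and gives no explicit value of $C$. The sets $\{0,1\}^d\subseteq\ZZ^d$ show that $k^\eta$ cannot be replaced by a function of order $o(\log k)$, and it would be interesting to reach $\log k$. Finally, we could not decide whether $K^2$ can be replaced by $K$ in Theorem~\ref{t:energy}, which would cover all energies above~$|A|^{2+\eps}$.

\section{Preliminaries}

All random variables are finitely supported and logarithms are natural. We write $Y^{(k)}$ for a sum of $k$ independent copies of $Y$, with $Y^{(0)}=0$. A variable $Y$ is called \emph{$(\eta,D)$-slow} if $H(Y^{(k)})\le Dk^\eta$ for all $k\ge 1$. For independent $Y$ and $Q$ we set
\[
 J(Y,Q)=I(Y;Y+Q)=H(Y+Q)-H(Q)\,.
\]
We think of $Q$ as noise. Unless stated otherwise, noise is independent of everything else. For independent $Y,Y',Q,R$ we have
\begin{align}
 0\le J(Y,Q+R)&\le J(Y,Q)\,,\label{e:J1}\\
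 J(Y+Y',Q)&\le J(Y,Q)+J(Y',Q)\,,\label{e:J2}\\
 J(Y,R)&\le J(Y,Q)+J(Q,R)\,,\label{e:J3}\\
 J(Y,Y^{(k)})&\le H(Y^{(k)})/k\,.\label{e:J4}
\end{align}
Here~\eqref{e:J1} is data processing and goes back to Kaimanovich and Vershik~\cite{KV}. The next two estimates follow from it by means of the identity $J(Y+Y',Q)=J(Y,Q)+J(Y',Q+Y)$. Moreover, \eqref{e:J1} shows that $H(Y^{(k)})$ is a concave function of $k$, whence~\eqref{e:J4}. We shall also use that
\begin{equation}\label{e:J5}
 J(Y,Q)-J(Y,Q+R)\ \text{ is a concave function of the law of }Y\,.
\end{equation}
Indeed, it differs from $H(Y+Q\mid Y+Q+R)$ by a term not involving $Y$.

In the first of our two lemmas, pairs of distributions are regarded as points of a convex set, and a \emph{mixture} is a finite convex combination. The two members of a pair are always sampled independently.

\begin{lem}\label{l:dec}
Given $\eta\in(0,1)$ and $\beta\in(0,2^\eta)$ there is a constant $C$ for which the following holds. Let $Q$ be symmetric and $(\eta,D)$-slow, let $R$ be arbitrary, and put
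\[
 \Phi(Y_1,Y_2)=J(Y_1+Y_2,Q)-\tfrac\beta2\bigl(J(Y_1,R)+J(Y_2,R)\bigr)\,.
\]
Then every pair $(X_1,X_2)$ is a mixture of pairs $(Y_1^\omega,Y_2^\omega)$ such that
\[
 \EE_\omega\Phi(Y_1^\omega,Y_2^\omega)\le\Phi(X_1,X_2)
\]
and each $Y_i^\omega$ is $\bigl(\eta,C(H(Y^\omega_1)+H(Y_2^\omega)+D)\bigr)$-slow.
\end{lem}

\begin{proof}
The pairs supported on the supports of $X_1$ and $X_2$ form a compact convex set on which $\Phi$ is continuous. The convex hull of the graph of $\Phi$ is therefore compact, and some representation of $(X_1,X_2)$ as a mixture minimises the average of $\Phi$. Let $(Y_1,Y_2)$ be a pair occurring in it with positive weight. Then no representation of $(Y_1,Y_2)$ as a mixture has an average below $\Phi(Y_1,Y_2)$.

Put $Y=Y_1+Y_2$, $T=Y+Q$, and $j(n)=J(T,T^{(n)})$. The function $j$ is nonincreasing. For $n\ge 1$ take independent copies $N_1,N_2$ of $T^{(n)}$ and let $O_i=Y_i+N_i$. Given $(O_1,O_2)$, the variables $Y_1$ and $Y_2$ remain independent. Hence conditioning on $(O_1,O_2)$ cannot lower the average of $\Phi$, which means
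\begin{equation}\label{e:first}
 I(T;O_1,O_2)\le\tfrac\beta2\sum_{i=1}^2I(Y_i+R;O_i)\le\tfrac\beta2\sum_{i=1}^2J(Y_i,T^{(n)})\,.
\end{equation}
By~\eqref{e:J1} the last sum is at most
\[
 J(Y_1,T^{(n-1)})+J(Y_2,T^{(n-1)}+Y_1)=J(Y,T^{(n-1)})\le j(n-1)\,.
\]
To bound the left side of~\eqref{e:first} from below, set $N=N_1+N_2$. Since $Q$ is symmetric,
\[
 I(Y;Y+N\mid T)=H(N-Q\mid T)-H(N)\le J(Q,N)\,.
\]
Using $I(Y,T;Y+N)=J(Y,N)$ and~\eqref{e:J2} we obtain
\[
 I(T;O_1,O_2)\ge I(T;Y+N)\ge J(Y,N)-J(Q,N)\ge j(2n)-2J(Q,N)\,.
\]
Furthermore, $J(Q,N)\le J(Q,Q^{(2n)})\le D(2n)^{\eta-1}$ by~\eqref{e:J1} and~\eqref{e:J4}. Altogether,
\[
 j(2n)\le\tfrac\beta2\,j(n-1)+2D(2n)^{\eta-1}\,.
\]

So the numbers $b_i=2^{i(1-\eta)}j(2^{i+1}-2)$ satisfy $b_0=H(T)$ and $b_{i+1}\le\beta2^{-\eta}b_i+2D$. They are all bounded by $b=H(T)+2D/(1-\beta2^{-\eta})$. Consequently,
\[
 H(T^{(k)})=\sum_{n<k}j(n)\le\sum_{2^i\le k}2^{i+1}j(2^{i+1}-2)\le\frac{2b\,k^\eta}{1-2^{-\eta}}\,.
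\]
It remains to note that $H(Y_i^{(k)})\le H(T^{(k)})$ and $H(T)\le H(Y_1)+H(Y_2)+D$.
\end{proof}

The second lemma takes us from entropy back to sets.

\begin{lem}\label{l:set}
Given $\eta,\gamma\in(0,1)$ and $C_1>0$ there is a constant $C$ such that the following holds. If $Y$ takes at most $n\ge2$ values and is $(\eta,C_1\log n)$-slow, then its support contains a set $A'$ with
\[
 \log|A'|\ge H(Y)-\gamma\log n-\log2\qquad\text{and}\qquad |kA'|\le n^{Ck^{2\eta}}\quad\text{for all }k\ge1\,.
\]
\end{lem}

\begin{proof}
Put $\ell=\log n$. For $a$ in the support of $Y$ let $\kappa_k(a)$ be the Kullback--Leibler divergence $D_{\rm KL}(a+Y^{(k)}\,\|\,Y^{(k+1)})$. By~\eqref{e:J4},
\[
 \EE\kappa_k(Y)=J(Y,Y^{(k)})\le C_1k^{\eta-1}\ell\,.
\]
Set $\Lambda=C_1/(\gamma(1-2^{-\eta}))$ and let $A'$ consist of those $a$ for which $\kappa_k(a)\le\Lambda k^{2\eta-1}\ell$ whenever $k$ is a power of two. Markov's inequality gives $\mathbb P(Y\notin A')\le\gamma$, and therefore $H(Y)\le\log2+\log|A'|+\gamma\ell$.

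Let $k$ be a power of two. The divergence is additive on product measures and does not increase under maps. So every $s=a_1+\dots+a_k\in kA'$ satisfies
\[
 D_{\rm KL}(s+Y^{(k^2)}\,\|\,Y^{(k^2+k)})\le\sum_{i=1}^k\kappa_k(a_i)\le\Lambda k^{2\eta}\ell\,.
\]
If $S$ is uniform on $kA'$ and $p$ denotes the law of $Y^{(k^2+k)}$, it follows that
\[
 \log|kA'|\le H(S+Y^{(k^2)})\le-\EE\log p(S+Y^{(k^2)})\le H(Y^{(k^2)})+\Lambda k^{2\eta}\ell\,.
\]
The right side is at most $(C_1+\Lambda)k^{2\eta}\ell$. As $|kA'|$ is nondecreasing in $k$, we can take $C=4(C_1+\Lambda)$.
\end{proof}

\section{The proof of Theorem~\ref{t:ent}}

Most of this section is devoted to showing that a variable of sublinear growth can be hidden almost entirely by noise of arbitrarily slow growth.

\begin{prop}\label{p:gap}
Given $\eta,\theta\in(0,1)$ and $C_0,\gamma>0$ there is a constant $D$ such that for every $\ell>0$ and every $(\theta,C_0\ell)$-slow variable $X$ there is an $(\eta,D\ell)$-slow variable $Q$ with $J(X,Q)\le\gamma\ell$.
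\end{prop}

Assume that this fails for some $\eta,\theta,C_0,\gamma$. For every positive integer $\nu$ choose an abelian group $G_\nu$, a number $\ell_\nu$, and a variable $X_\nu$ in $G_\nu$ showing that $D=\nu$ does not work.

Until we reach a contradiction, a \emph{variable of dimension $d$} is a sequence $Y=(Y_\nu)$ of random elements of the groups $G_\nu^d$ with $H(Y_\nu)=O(\ell_\nu)$. All operations are performed termwise. Fix a nonprincipal ultrafilter, and let $\bH$ and $\bJ$ denote the limits of $H/\ell_\nu$ and $J/\ell_\nu$ along it. Call $Q$ \emph{tame} if there is some $D$ such that every $Q_\nu$ is $(\eta,D\ell_\nu)$-slow. Independent sums of tame variables are tame, and so are their images under integer matrices. A tuple is tame if its coordinates are. We define
\[
 W(Y)=\inf\{\bJ(Y,Q)\colon Q\text{ is tame and has the same dimension as }Y\}\,.
\]
This quantity depends only on the laws of the $Y_\nu$, and $0\le W(Y)\le\bH(Y)$. Our sequence $X=(X_\nu)$ satisfies
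\begin{equation}\label{e:X}
 W(X)\ge\gamma\qquad\text{and}\qquad\bH(X^{(k)})\le C_0k^\theta\quad\text{for all }k\ge1\,.
\end{equation}

The first thing to check is that $W$ behaves like the entropy in a quotient group. For a tame $Q$ of dimension one and $Y$ of dimension $d$ we write $W_Q(Y)=\bJ(Y,Q^{\otimes d})$, where $Q^{\otimes d}$ is a tuple of independent copies of $Q$.

\begin{lem}\label{l:W}
The function $W$ has the following properties.
\begin{enumerate}
\item[(a)] It vanishes on tame variables, and $W(\pi Y)\le W(Y)$ for every integer matrix $\pi$.
\item[(b)] Given $\eps>0$ and finitely many variables, there is a symmetric tame $Q$ such that $W\le W_Q\le W+\eps$ holds for all of them.
\item[(c)] We have $W(Y_1,Y_2,Y_3)+W(Y_3)\le W(Y_1,Y_3)+W(Y_2,Y_3)$. Moreover, $W(Y_1,Y_2)\le W(Y_1)+W(Y_2)$, with equality if $Y_1$ and $Y_2$ are independent.
\end{enumerate}
\end{lem}

\begin{proof}
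If $Q$ is tame, then so is $Q^{(k)}$, and $\bJ(Q,Q^{(k)})\to0$ by~\eqref{e:J4}. Data processing gives $J(\pi Y,\pi Q)\le J(Y,Q)$. This proves~(a).

For~(b) let $R=(R_1,\dots,R_d)$ be tame, and let $Q$ be the sum of independent copies of $R_1^{(k)},\dots,R_d^{(k)}$. Then
\[
 \bJ(R,Q^{\otimes d})\le\sum_i\bJ(R_i,Q)\le\sum_i\bJ(R_i,R_i^{(k)})\,,
\]
which tends to zero as $k\to\infty$. So~\eqref{e:J3} shows that $W(Y)=\inf_QW_Q(Y)$. Adding an independent tame variable to $Q$ does not increase $W_Q$. We may therefore add up the noises required by the individual variables and then subtract an independent copy of the sum.

Finally, $W_Q(Y)=\bH(Y+Q^{\otimes d})-d\,\bH(Q)$. So $W_Q$ inherits the properties in~(c) from Shannon entropy, and~(b) transfers them to $W$.
\end{proof}

Put $W(Y\mid Y')=W(Y,Y')-W(Y')$. By the lemma, $W$ obeys the chain rule and the usual Shannon inequalities, with integer linear combinations in the role of functions. Furthermore, a variable $N$ with $W(N)=0$ can be adjoined to any tuple without changing~$W$. Hence two variables whose difference $N$ has $W(N)=0$ are interchangeable.

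By a \emph{form} we mean an integer linear combination of finitely many independent copies of $X$. We look for two almost independent forms with a small sum.

\begin{lem}\label{l:forms}
For every $\delta>0$ there are forms $U,V$, a tuple $w$ of forms, and a number $a>0$ such that
\[
 W(U\mid w)=W(V\mid w)=a\,,\quad W(U,V\mid w)\ge(2-\delta)a\,,\quad W(U+V\mid w)\le(1+\delta)a\,.
\]
\end{lem}

\begin{proof}
Choose $r$ with $(1+\delta)^r>r+1$, and put $t=2^r$ and $m=2^{t-1}$. A \emph{type} is a pair $\tau=(Z,v)$ consisting of a form and a tuple of forms. Given independent copies $(Z_i,v_i)$ of it, we set
\[
 f_k(\tau)=W(Z_1+\dots+Z_k\mid v_1,\dots,v_k)\qquad\text{and}\qquad g(\tau)=2f_1(\tau)-f_2(\tau)\,,
\]
with $f_0=0$. The sequence $(f_k)$ is concave. To see this, let $Y$ be the sum of $Z_3,\dots,Z_{k+2}$ and note that, conditionally on all the $v_i$,
\[
 W(Z_1,Y,Z_2)+W(Z_1+Y+Z_2)\le W(Z_1+Y,Z_2)+W(Z_1,Y+Z_2)\,.
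\]

Each type has two children,
\[
 \tau^+=\bigl(Z_1+Z_2,(v_1,v_2)\bigr)\qquad\text{and}\qquad\tau^-=\bigl(Z_1,(v_1,v_2,Z_1+Z_2)\bigr)\,.
\]
Let $\Delta_k(\tau)=2f_k(\tau)-f_k(\tau^+)-f_k(\tau^-)$. Take $2k$ independent copies $(Z_i,v_i)$, $(Z'_i,v'_i)$ and write $\bar v$ for the tuple of all $v_i$ and $v'_i$. The chain rule yields
\begin{equation}\label{e:Delta}
 \Delta_k(\tau)=W\Bigl(\sum_iZ_i\Bigm|\bar v,\sum_i(Z_i+Z'_i)\Bigr)-W\Bigl(\sum_iZ_i\Bigm|\bar v,(Z_i+Z'_i)_{i\le k}\Bigr)\ge0\,.
\end{equation}
As $\Delta_1=0$, we also have $g(\tau^+)+g(\tau^-)=2g(\tau)+\Delta_2(\tau)\ge2g(\tau)$.

By~\eqref{e:X} the equation $W(X^{(2k)})=2W(X^{(k)})$ cannot hold for all $k$. So for some $k$ the type $\tau_0=(X^{(k)},\varnothing)$ satisfies $g(\tau_0)>0$. Consider the successive generations of its descendants. In each of them the average of $g$ is at least $g(\tau_0)$. The average of $f_m$ is nonnegative, and from one generation to the next it drops by half the average of $\Delta_m$. Hence the averages of $\Delta_m$ tend to zero, and there is a type $\tau=(Z,v)$ with
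\begin{equation}\label{e:type}
 0\le\Delta_m(\tau)<\delta g(\tau)/t\,.
\end{equation}
From now on $f_k$, $g$, and $\Delta_m$ refer to this type.

Index $2m$ independent copies $(Z_x,v_x)$ of $\tau$ by the points $x\in\{0,1\}^t$. Let $w$ consist of all $v_x$ and the total sum $\sum_xZ_x$. For every $I\subseteq\{0,1\}^t$ concavity gives
\begin{equation}\label{e:subsum}
 W\Bigl(\sum_{x\in I}Z_x\Bigm|w\Bigr)=f_{|I|}+f_{2m-|I|}-f_{2m}\le u\,,\qquad\text{where }u=2f_m-f_{2m}\,.
\end{equation}
The forms $S_j=\sum_{x\colon x_j=1}Z_x$ satisfy $W(S_j\mid w)=u$. Conditioning further on all $Z_x$ except one with $x_j=0$ and one with $x_j=1$ shows $u\ge g>0$.

Now pair up the points of $\{0,1\}^t$ that differ only in coordinate $j$. Every $S_i$ with $i\ne j$ is a sum over a union of such pairs. So~\eqref{e:Delta} implies $W(S_j\mid w,(S_i)_{i\ne j})\ge u-\Delta_m$, and therefore
\begin{equation}\label{e:indep}
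 W(S_1,\dots,S_q\mid w)\ge q(u-\Delta_m)\qquad\text{for all }q\le t\,.
\end{equation}
On the other hand, $S_1+\dots+S_t=\sum_x(x_1+\dots+x_t)Z_x$. Expanding the coefficients in base two, we can write this as $\sum_{i=0}^r2^i\sum_{x\in I_i}Z_x$ for suitable sets $I_i$. By~\eqref{e:subsum}, the numbers $a_i=W(S_1+\dots+S_{2^i}\mid w)$ thus satisfy
\[
 a_0=u\qquad\text{and}\qquad a_r\le(r+1)u<(1+\delta)^ru\,.
\]
Let $i<r$ be the first index with $a_{i+1}\le(1+\delta)a_i$, so that $a=a_i\ge u$. Put $q=2^i$ and
\[
 U=S_1+\dots+S_q\,,\qquad V=S_{q+1}+\dots+S_{2q}\,.
\]
By symmetry $W(V\mid w)=W(U\mid w)=a$, and $W(U+V\mid w)=a_{i+1}\le(1+\delta)a$. Finally, data processing, \eqref{e:indep}, and~\eqref{e:type} yield
\begin{align*}
 2a-W(U,V\mid w)&\le W(S_1,\dots,S_q\mid w)+W(S_{q+1},\dots,S_{2q}\mid w)-W(S_1,\dots,S_{2q}\mid w)\\
 &\le2q\Delta_m\le\delta g\le\delta a\,.\qedhere
\end{align*}
\end{proof}

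Fix $\delta\in(0,1/36]$ with $1+12\delta<2^\eta$, and take $U,V,w,a$ from Lemma~\ref{l:forms}. The next step replaces almost independence by exact conditional independence. We write $J(Y,Q\mid z)=H(Y+Q\mid z)-H(Q)$.

\begin{lem}\label{l:bsg}
There are a variable $z$, distributed jointly with $U$, and a symmetric tame $Q$ such that the following holds. If $U_1,U_2$ are conditionally independent copies of $U$ given~$z$, then
\[
 \bJ(U_1+U_2,Q\mid z)\le(1+5\delta)a\,.
\]
Moreover, $\bJ(U,R\mid z)\ge(1-3\delta)a$ for every tame $R$.
\end{lem}

\begin{proof}
Put $Y=(U,V,w)$ and $y=(U+V,w)$. Choose a tame $P$ with $\bJ(y,P)\le W(y)+\delta a$, and let $z=y+P$. For every tame $R$ we have
\[
 \bJ(U,R\mid z)=\bJ\bigl((U,y),(R,P)\bigr)-\bJ(y,P)\ge W(Y)-W(y)-\delta a\ge(1-3\delta)a\,,
\]
which is the second claim.

Let $Y_i=(U_i,V_i,w_i)$, $i=1,2$, be conditionally independent copies of $Y$ given $z$. The difference $z-(U_i+V_i,w_i)$ has the law of $P$. So for the purpose of computing $W$ the three variables $z$, $(U_1+V_1,w_1)$, and $(U_2+V_2,w_2)$ are interchangeable.

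If independent noise is added to $Y_1$ and to $Y_2$, then the mutual information of the results is at most $I(Y_1;z)=J(y,P)$. Together with Lemma~\ref{l:W}(b) this gives
\[
 W(Y_1,Y_2)\ge2W(Y)-W(y)-\delta a\ge W(w)+(3-4\delta)a\,.
\]
The variable $F=U_1-V_2$ is interchangeable with $U_2-V_1$. By submodularity,
\[
 W(F,w_1)+W(Y_1,Y_2)\le W(U_1,V_2,w_1)+W(U_2,V_1,w_1)\le2W(w)+4a\,.
\]
Thus $W(F\mid w_1)\le(1+4\delta)a$. Since $U_1+U_2=F+(U_2+V_2)$, we conclude that
\[
 W(U_1+U_2\mid z)=W(F\mid z)\le W(F\mid w_1)\le(1+4\delta)a\,.
\]
Lastly, let $Q$ be tame and let $\tilde z$ arise from $z$ by adding independent copies of $Q$ to its coordinates. Then
\[
 \bJ(U_1+U_2,Q\mid z)\le\bJ(U_1+U_2,Q\mid\tilde z)=W_Q(U_1+U_2,z)-W_Q(z)\,.
\]
By Lemma~\ref{l:W}(b) there is a symmetric tame $Q$ for which the right side is at most $W(U_1+U_2\mid z)+\delta a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
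We shall construct tame noise which hides $U$ better than the definition of $W(U)$ allows. Choose a tame $R$ with
\begin{equation}\label{e:R}
 \bJ(U,R)\le W(U)+\delta a/2\,.
\end{equation}
Since $U$ is a form, \eqref{e:X} implies $\bH(U^{(L)})=O(L^\theta)$. So we can fix an integer $L$ with $3\bH(U^{(L)})/L\le\delta a/2$.

Put $\beta=1+12\delta$. For every $\nu$ and every value of $z_\nu$, apply Lemma~\ref{l:dec} with $Q_\nu$, $R_\nu$, and $\beta$ to two copies of the conditional law of $U_\nu$. Let $\omega$ record the value of $z_\nu$, the pair in the resulting mixture, and a uniformly random choice of one of its two members. This represents the law of $U_\nu$ as a mixture of laws $Y^\omega$. Each $Y^\omega$ is $(\eta,\rho_\omega)$-slow for some $\rho_\omega$, and the concavity of entropy gives $\EE_\omega\rho_\omega=O(\ell_\nu)$.

The first term of $\Phi$ is nonnegative, so $\beta\,\EE_\omega J(Y^\omega,R_\nu)$ is at least the negative of the average value of $\Phi$. Lemma~\ref{l:bsg} therefore yields
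\begin{equation}\label{e:seen}
 \lim_\nu\frac{\EE_\omega J(Y^\omega,R_\nu)}{\ell_\nu}\ge\frac{\beta(1-3\delta)-(1+5\delta)}{\beta}\,a\ge\frac{3\delta a}{2}\,.
\end{equation}

Sample $\omega_1,\omega_2,\dots$ independently, and let $e_l$ be the expected entropy of the independent sum $Y^{\omega_1}+\dots+Y^{\omega_l}$. Then $e_L\le H(U_\nu^{(L)})$. By~\eqref{e:J1} the differences $e_{l+1}-e_l$ are nonincreasing, so $e_{L+1}-e_L\le H(U_\nu^{(L)})/L$. Markov's inequality now allows us to fix $\omega_1,\dots,\omega_L$ in such a way that $\sum_l\rho_{\omega_l}\le3L\,\EE_\omega\rho_\omega$ and that $R'_\nu=Y^{\omega_1}+\dots+Y^{\omega_L}$ satisfies
\begin{equation}\label{e:hidden}
 \EE_\omega J(Y^\omega,R'_\nu)\le3H(U_\nu^{(L)})/L\,.
\end{equation}
The first condition makes $R'=(R'_\nu)$ tame. By~\eqref{e:J5} and~\eqref{e:J1},
\[
 J(U_\nu,R_\nu)-J(U_\nu,R_\nu+R'_\nu)\ge\EE_\omega\bigl(J(Y^\omega,R_\nu)-J(Y^\omega,R'_\nu)\bigr)\,.
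\]
In view of~\eqref{e:seen} and~\eqref{e:hidden} this gives $\bJ(U,R+R')\le\bJ(U,R)-\delta a$. By~\eqref{e:R} the right side is smaller than $W(U)$, which is impossible because $R+R'$ is tame.
\end{proof}

We return to ordinary random variables.

\begin{proof}[Proof of Theorem~\ref{t:ent}]
We may assume $\eta<1$. If $n$ is bounded in terms of $\eta$, then the whole support of $X$ will do, for it satisfies $|kA'|\le(k+1)^n$. So let $n$ be large, and put $\ell=\log n$, $\gamma=\eta/5$, and
\[
 h=H(X\mid X+Z)=H(X)+H(Z)-H(X+Z)\,.
\]
All implied constants below depend only on $\eta$.

Set $\beta=2-\gamma$ and choose $\theta\in(0,1)$ with $2^\theta>\beta$. Apply Lemma~\ref{l:dec} to the pair $(X,Z)$, with $\theta$ in place of $\eta$ and with $Q=R=0$. Here $\Phi(X,Z)\le-h+\gamma\ell$, while $H(Y_1+Y_2)\ge H(Y_2)$ implies $\Phi(Y_1,Y_2)\ge-H(Y_1)$ for every pair. We thus obtain a $(\theta,O(\ell))$-slow variable $Y$, taking values in the support of $X$, with $H(Y)\ge h-\gamma\ell$.

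Proposition~\ref{p:gap} provides an $(\eta/2,O(\ell))$-slow variable $Q$ with $J(Y,Q)\le\gamma\ell$. By subtracting an independent copy we can make $Q$ symmetric. Apply Lemma~\ref{l:dec} again, now to the pair $(Y,Y)$, with $\eta/2$, $\beta=1$, this $Q$, and $R=0$. By~\eqref{e:J2} we have $\Phi(Y,Y)\le2\gamma\ell-H(Y)$, while $\Phi(Y_1,Y_2)\ge-\max_iH(Y_i)$ for every pair. Hence there is an $(\eta/2,O(\ell))$-slow variable $Y'$, taking values in the support of $X$, with $H(Y')\ge h-3\gamma\ell$.

Finally, Lemma~\ref{l:set} turns $Y'$ into a set $A'$ which satisfies~\eqref{e:slow} and
\[
 \log|A'|\ge h-4\gamma\ell-\log2\ge h-\eta\ell\,.\qedhere
\]
\end{proof}

\section{The proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $K\ge1$, a single part suffices when $n$ is bounded in terms of $\eta$. So let $n$ be large. Given a nonempty set $A_0\subseteq A$, let $X$ and $Z$ be independent and uniform on $A_0$ and $B$, respectively. Then $H(X\mid X+Z)\ge\log(|A_0|/K)$. By Theorem~\ref{t:ent} with $\eta/2$ in place of $\eta$, some $A'\subseteq A_0$ with $|A'|\ge|A_0|/(Kn^{\eta/2})$ satisfies~\eqref{e:slow}. Removing such sets one after another exhausts $A$ in at most $Kn^{\eta/2}\log n+1\le Kn^\eta$ steps.
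\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Let $r(s)$ be the number of pairs in $A^2$ with sum $s$. Let $(X,Y)$ take each value $(a,b)\in A^2$ with probability $r(a+b)/E(A)$. Then $S=X+Y$ takes the value $s$ with probability $r(s)^2/E(A)$, whence
\begin{equation}\label{e:E}
 2H(X,Y)-H(S)=\log E(A)\,.
\end{equation}
Let $X'$ be a conditionally independent copy of $X$ given $Y$, and put $S'=X'+Y$. Each of the pairs $(X,X')$ and $(S,S')$ determines $X-X'$, and together they determine $(X,X',Y)$. Submodularity and $H(X,X',Y)=2H(X,Y)-H(Y)$ give
\[
 H(X-X')\le2H(X)+2H(S)-2H(X,Y)+H(Y)\,.
\]
Combining this with~\eqref{e:E} we find
\begin{align*}
 H(X\mid X-X',Y)&=2H(X\mid Y)-H(X-X'\mid Y)\\
 &\ge2\log E(A)-2H(X)-3H(Y)\ge\log(|A|/K^2)\,.
\end{align*}
So for some value of $Y$ the conditional laws of $X$ and $-X'$ form an independent pair to which Theorem~\ref{t:ent} applies with $n=|A|$ and yields the desired set.
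\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:alg}]
Assume $\eta<1$, put $\ell=\log|A|$, and let $\eta_0\in(0,\eta/2]$. Under either hypothesis our theorems provide a set $A'\subseteq A$ with $|A'|\ge|A|^{1-\eta/2}/K$ and $\log|kA'|\le Ck^{\eta_0}\ell$ for all $k$, where $C=C(\eta_0)$.

For~(a) take $\eta_0=\eta/2$, and let $\{x_1,\dots,x_r\}$ be a maximal subset of $A'$ whose subset sums are distinct. Then $2^r\le(r+1)\exp(Cr^{\eta_0}\ell)$, whence $r=O_\eta(\ell^{1/(1-\eta_0)})=O_\eta(\ell^{1+\eta})$. By maximality, every element of $A'$ has the required form.

For~(b) we use the entropy form of the main theorem of~\cite{GGMT2}. It states that for independent variables $Z_1,Z_2$ in a group of exponent dividing $m$ there is a finite subgroup whose uniform distribution $\Upsilon$ satisfies $d[Z_1;\Upsilon]\le c_md[Z_1;Z_2]$. Here $c_m$ depends only on~$m$, and $d[Z_1;Z_2]=H(Z_1-Z_2)-\frac12H(Z_1)-\frac12H(Z_2)$. Choose $\eta_0$ with $c_m(4^{\eta_0}-1)\le1/4$ and an integer $k_0$ with $k_0^{\eta_0}\ge2C/\eta$. Let $Y$ be uniform on $A'$.

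Suppose that $V$ is a finite subgroup whose quotient map $\pi$ satisfies $H(\pi Y)>\eta\ell/2$. Let $k$ be a power of two maximising $k^{-2\eta_0}H(\pi Y^{(k)})$. Then $k\le k_0$, and $Z=\pi Y^{(k)}$ satisfies $H(Z)>\eta\ell/2$ and $d[Z;-Z]\le(4^{\eta_0}-1)H(Z)$. So there is a subgroup $V'\supseteq V$ such that $Z$ has distance at most $H(Z)/4$ from the uniform distribution on $V'/V$. If $\pi'$ is the quotient map of $V'$, this distance equals $H(\pi'Y^{(k)})+\frac12(\log|V'/V|-H(Z))$. As $H(Z)\le H(\pi'Y^{(k)})+\log|V'/V|$, we infer
\[
 H(\pi'Y^{(k)})\le\tfrac12H(Z)\qquad\text{and}\qquad\log|V'/V|\le\tfrac32H(Z)\,.
\]
The quantity $H(\pi Y^{(j)}\mid\pi'Y^{(j)})$ is nondecreasing in $j$. Consequently,
\[
 H(\pi Y^{(k_0)})-H(\pi'Y^{(k_0)})\ge\tfrac12H(Z)\ge\max\bigl\{\tfrac14\eta\ell,\ \tfrac13\log|V'/V|\bigr\}\,.
\]
Starting from the trivial subgroup and iterating, we therefore arrive at a subgroup $V$ with $H(\pi Y)\le\eta\ell/2$ and $\log|V|\le3H(Y^{(k_0)})=O_{m,\eta}(\ell)$. One of its cosets contains at least $|A|^{-\eta/2}|A'|$ elements of $A'$.
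\end{proof}

\end{document}
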